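\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\vv}{\langle v\rangle}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Sharp Gaussian bounds for the Landau equation]{Sharp Gaussian bounds for the inhomogeneous Landau equation with hard potentials, conditional on mass, energy, and temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak solutions of the inhomogeneous Landau equation for every $\gamma>0$. We assume that the mass density is bounded above and below, the energy density above, and the temperature below. No bound on the entropy, the pressure tensor, or the solution itself is assumed. We prove that $f\le C\exp(Ct^{-2/\gamma}-\alpha|v|^2)$ for all $\alpha$ below an explicit threshold. The threshold and the power of $t$ are optimal, and none of the four assumptions can be dropped. We also find the exact Gaussian rate of decay of every such solution. It is determined by the mass density and pressure tensor at the same time, locally in $x$ if $\gamma>1$, globally if $\gamma<1$, and through a control problem if $\gamma=1$.
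\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and $\gamma>0$. The Landau equation for a particle density $f(t,x,v)\ge0$ on $(0,T]\times\R^d\times\R^d$ is
\begin{equation}\label{e:main}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot(\bar a\nabla_vf+\bar bf).
\end{equation}
With $|p\wedge\xi|^2=|p|^2|\xi|^2-(p\cdot\xi)^2$, the symmetric matrix $\bar a$, the vector $\bar b=-\nabla_v\cdot\bar a$, and the scalar $\bar c=\nabla_v\cdot\bar b$ are given by
\begin{gather*}
\bar a\,\xi\cdot\xi=\int_{\R^d}|v-w|^\gamma|(v-w)\wedge\xi|^2f(t,x,w)\dd w,\\
\bar b=(d-1)\int_{\R^d}|v-w|^\gamma(v-w)f(t,x,w)\dd w,\qquad
\bar c=(d-1)(d+\gamma)\int_{\R^d}|v-w|^\gamma f(t,x,w)\dd w.
\end{gather*}
A constant factor in the kernel has been absorbed into $f$. The macroscopic state of the gas is described by
\begin{align*}
M_f&=\int f\dd v&&\text{(mass density)},&u_f&=\frac1{M_f}\int vf\dd v&&\text{(mean velocity)},\\
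E_f&=\int|v|^2f\dd v&&\text{(energy density)},&\theta_f&=\frac1{dM_f}\int|v-u_f|^2f\dd v&&\text{(temperature)}.
\end{align*}
Our standing assumption is that, for almost every $(t,x)$,
\begin{equation}\label{e:hydro}
0<m_0\le M_f\le M_0,\qquad E_f\le e_0M_f,\qquad\theta_f\ge\theta_0>0.
\end{equation}
It involves only the unknowns of the compressible Euler equations. Constants depending only on $d,\gamma,m_0,M_0,e_0,\theta_0$ are called \emph{universal}. In particular, they do not depend on $T$.

We call $f\ge0$ a \emph{weak solution} if $f$, $\nabla_vf$, and $(\partial_t+v\cdot\nabla_x)f$ belong to $L^2_{loc}((0,T]\times\R^{2d})$, the moment
\[G_f(t,x)=\int|v|^{2+\gamma}f\dd v\]
is bounded on $(s,T]\times\R^d$ for each $s>0$, and \eqref{e:main} holds in distributions. The condition on $G_f$ gives a meaning to $\bar a$, and our main estimates do not depend on it quantitatively. We assume neither that $f$ is bounded nor that it is periodic or decaying in $x$.

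Snelson \cite{S} considered bounded weak solutions with $\gamma\in(0,1]$ (remarking that $\gamma<2$ suffices). He assumed bounds on the mass and energy and an upper bound on the entropy density $H_f=\int f\log f\dd v$. He proved $f\le J(t)e^{-\beta(t)|v|^2}$, where $J$ and $\beta$ depend only on these bounds and $\beta(t)\to0$ as $t\to0$. His hypotheses imply \eqref{e:hydro}, by the Gibbs inequality $H_f\ge M_f\log M_f-\frac d2M_f\log(2\pi e\theta_f)$. Our first result weakens the hypotheses and replaces $\beta(t)$ by a constant.

\begin{theorem}\label{t:main}
Let $\gamma>0$, and let $f$ be a weak solution of \eqref{e:main} satisfying \eqref{e:hydro}. Then $f$ is continuous, and for every $0<\alpha<\alpha_*:=\dfrac{d-1}{2e_0}$,
\begin{equation}\label{e:gauss}
f(t,x,v)\le C_\alpha\exp\big(C_\alpha t^{-2/\gamma}-\alpha|v|^2\big),\qquad(t,x,v)\in(0,T]\times\R^{2d},
\end{equation}
where $C_\alpha$ depends only on $\alpha$ and universal constants. Moreover, with $C$ and $N$ universal,
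\[f(t,x,v)\le C(1+t^{-N}),\qquad G_f(t,x)\le C(1+t^{-1}).\]
\end{theorem}

The entropy bound is therefore a consequence of \eqref{e:hydro} at positive times. By \cite[Corollary 1.2]{S}, when $\gamma\in(0,1]$, bounded weak solutions with $M_f$ bounded above and below and $E_f,H_f,G_f$ bounded above are smooth, with Gaussian bounds on all derivatives. Applying this on $[t_0/2,T]$ gives the following.

\begin{corollary}
If $\gamma\in(0,1]$, every weak solution satisfying \eqref{e:hydro} is $C^\infty$. For $t\ge t_0>0$, each derivative obeys a Gaussian bound depending only on its order, $t_0$, and universal constants.
\end{corollary}

Our second result identifies the Gaussian rate of each individual solution. For a unit vector $\omega$, define the \emph{transverse temperature} and its maximum by
\[\theta_\perp(t,x,\omega)=\frac1{(d-1)M_f}\int|(v-u_f)\wedge\omega|^2f\dd v,\qquad\theta^*(t,x)=\max_{|\omega|=1}\theta_\perp(t,x,\omega).\]
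Thus $\theta^*$ is the mean of the $d-1$ largest eigenvalues of the velocity covariance matrix. We also put $\nu=(d-1)M_f$.

\begin{theorem}\label{t:tail}
Let $f$ be as in Theorem \ref{t:main}. For every $t\in(0,T]$ and $x\in\R^d$,
\[\lim_{|v|\to\infty}\frac{\log f(t,x,v)}{|v|^2}=-\frac1{2\Theta(t,x)},\]
where $\Theta$ is as follows.
\begin{enumerate}
\item[(a)] If $\gamma<1$, then $\Theta(t,x)=\sup_{y\in\R^d}\theta^*(t,y)$.
\item[(b)] If $\gamma=1$, then
\begin{equation}\label{e:control}
\Theta(t,x)=\sup_Y\int_0^\infty2\nu(t,Y(s))\,\theta_\perp(t,Y(s),Y'(s))\exp\Big(-\int_0^s2\nu(t,Y(s'))\dd s'\Big)\dd s,
\end{equation}
the supremum being over Lipschitz curves with $Y(0)=x$ and $|Y'|=1$ a.e.
\item[(c)] If $\gamma>1$, then $\Theta(t,x)=\theta^*(t,x)$.
\end{enumerate}
\end{theorem}

The tail is therefore isotropic to leading order, and is determined by the state of the gas at the same instant. The three cases arise because a particle of speed $R$ loses half its speed in time about $R^{-\gamma}$, during which it travels a distance about $R^{1-\gamma}$. Changing direction is far less unlikely than gaining speed. So the tail at $x$ consists of particles that came through the hottest places within reach, in the most favorable directions.

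Finally, Theorem \ref{t:main} is sharp in the standard range of parameters.

\begin{proposition}\label{p:sharp}
Let $d=3$ and $\gamma\in(0,1]$.
\begin{enumerate}
\item[(a)] For any $e_0>0$ and $\alpha>\alpha_*$, there is a solution with $M_f=1$, $E_f=e_0$, $\theta_f=e_0/3$ such that $e^{\alpha|v|^2}f(t)$ is unbounded for all small $t>0$.
\item[(b)] There is $c>0$ such that for any $\alpha>0$ and all sufficiently small $t$, some solution with $M_f=1$, $E_f=4$, $\theta_f=4/3$ has $\sup_ve^{\alpha|v|^2}f(t)\ge\exp(c\alpha t^{-2/\gamma})$ and $G_f(t)\ge c/t$.
\item[(c)] If any one of the four bounds in \eqref{e:hydro} is removed, no estimate $f(1,x,v)\le Ce^{-\alpha|v|^2}$ holds with $C,\alpha>0$ depending only on the other three.
\end{enumerate}
\end{proposition}

We do not decide the endpoint $\alpha=\alpha_*$, and we make no claim that $N$ is optimal.

\subsection{Related work}

Desvillettes--Villani \cite{DV05} proposed that kinetic solutions should be regular as long as density, mean velocity, and temperature are controlled. For the Landau equation this was proved with an additional entropy bound. The local H\"older estimate is due to Golse--Imbert--Mouhot--Vasseur \cite{GIMV}, moderately soft potentials were treated in \cite{CSS,HS}, and hard potentials in \cite{S}.

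The closest result without an entropy bound is that of Fern\'andez-Real, Ros-Oton, and Weidner \cite{FRW}, which also covers the Boltzmann equation. They prove an $L^\infty$ bound under two assumptions beyond the mass bounds. The first is a lower bound on \emph{two} eigenvalues of the pressure tensor. The second is a quantitative bound on a moment of order $q>d$, with $q\ge2+\gamma$. They point out that their method does not reach a lower bound on the temperature alone. Theorem \ref{t:main} settles this case for the Landau equation with $\gamma>0$, using no moment above the second. The difficulty is that $f(t,x,\cdot)$ may concentrate on a line, where $\bar a$ degenerates. We replace ellipticity by a subelliptic inequality, Lemma \ref{l:coercive}(b).

For the spatially homogeneous equation, Desvillettes--Villani \cite{DV00} proved smoothing, generation of moments, and Maxwellian lower bounds. Fournier--Heydecker \cite{FH} showed that every solution other than a Dirac mass becomes smooth, and that $\int e^{a|v|^2}f\dd v\le C\exp(Ct^{-2/\gamma})$ for some small $a>0$. Estimate \eqref{e:gauss} is a pointwise, inhomogeneous form of their bound with the optimal range of exponents. To our knowledge, Theorem \ref{t:tail} is new even for homogeneous solutions.

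For local existence see \cite{ST}, and for a continuation criterion of a different kind see \cite{GHS}. Finite-time singularities for very hard potentials are constructed in \cite{BCGJVY}.

Several of our tools are borrowed. From \cite{S} we take the plan of using Gaussian barriers and then interpolating against the energy to control $G_f$. The local estimate uses the Kolmogorov kernel as in \cite{PP,GM}, with an integrable inverse ellipticity constant as in \cite{Tr}. Power-law barriers at large velocity are used in \cite{GHS}. The lower bound in Theorem \ref{t:tail} is a barrier version of the tube estimates of large deviation theory \cite{FW}.

\subsection{Notation}

We write $\vv=(1+|v|^2)^{1/2}$, $\hat p=p/|p|$, and $Q_r=(-r,0]\times B_r\times B_r$. Unless stated otherwise, $c$ and $C$ are universal and may change from line to line. The linear Landau operator is
\[\cL\psi=\partial_t\psi+v\cdot\nabla_x\psi-\nabla_v\cdot(\bar a\nabla_v\psi+\bar b\psi),\]
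which equals $\partial_t\psi+v\cdot\nabla_x\psi-\tr(\bar aD_v^2\psi)-\bar c\psi$ when $\psi$ is $C^2$ in $v$.

\section{Preliminaries}\label{s:prelim}

It suffices to prove our theorems for $f(s+t,x,v)$ and let $s\to0$. We therefore assume from now on that
\begin{equation}\label{e:G}
G_f\le G\quad\text{on }(0,T]\times\R^d,\qquad\text{for some }G\ge2,
\end{equation}
and we track the dependence on $G$. In the first two lemmas, $(t,x)$ is fixed and omitted.

\begin{lemma}\label{l:abc}
With $r=|v|+G^{1/(2+\gamma)}$, we have $|\bar a|\le Cr^{2+\gamma}$, $|\bar b|\le Cr^{1+\gamma}$, and $0\le\bar c\le Cr^\gamma$. For any $\eps>0$,
\begin{align*}
\bar a\,\hat v\cdot\hat v&\le(1+\eps)e_0M_f|v|^\gamma+C_\eps G,\\
\tr\bar a&\ge(d-1)M_f(|v|-\sqrt{e_0})_+^{2+\gamma},\\
\bar c&\le(1+\eps)(d-1)(d+\gamma)M_f|v|^\gamma+C_\eps G^{\gamma/(2+\gamma)}.
\end{align*}
\end{lemma}

\begin{proof}
H\"older's inequality gives $\int|w|^sf\le CG^{s/(2+\gamma)}$ for $0\le s\le2+\gamma$. The upper bounds follow from this, together with $|v-w|^\gamma\le(1+\eps)|v|^\gamma+C_\eps|w|^\gamma$ and $|(v-w)\wedge\hat v|\le|w|$. For the trace, apply Jensen's inequality to $\tr\bar a=(d-1)\int|v-w|^{2+\gamma}f$ and use $|u_f|\le\sqrt{e_0}$.
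\end{proof}

The next lemma is the only place in the proof of Theorem \ref{t:main} where the temperature bound is used.

\begin{lemma}\label{l:coercive}
Let $L=C_0G^{1/\gamma}$, with $C_0\ge1$ a large universal constant, and let $\delta_0=\frac2{d(3+\gamma)}$.
\begin{enumerate}
\item[(a)] For all $v$, $\ \bar a(v)\ge cL^{-12}(1+\|f\|_{L^2(B_L)})^{-4}\max\{1,|v|-L\}^\gamma I$.
\item[(b)] If $R\ge L$, $h\in H_0^1(B_R)$, and $|\{h\ne0\}|\le\mu\le1$, then
\[\int h^2\dd v\le CR^{4+\gamma}\mu^{\delta_0}\int(\bar a\nabla h\cdot\nabla h+h^2)\dd v.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[\iint|w^1-w^2|^2f(w^1)f(w^2)=2dM_f^2\theta_f\ge2dm_0^2\theta_0.\]
Pairs outside $B_L\times B_L$ contribute at most $8M_0GL^{-\gamma}$, and pairs with $|w^1-w^2|<c_1$ contribute at most $c_1^2M_0^2$. So for $C_0$ large and $c_1$ small, the set $S=\{(w^1,w^2)\in B_L\times B_L:|w^1-w^2|\ge c_1\}$ satisfies
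\begin{equation}\label{e:pairs}
\iint_Sf(w^1)f(w^2)\ge cL^{-2}.
\end{equation}

(a) One point of each pair in $S$ is at distance at least $c_1/2$ from $v$. Hence $\{w\in B_L:|w-v|\ge c_1/2\}$ has mass at least $c_2L^{-2}$.

For a unit vector $\xi$, the number $|(v-w)\wedge\xi|$ is the distance from $w$ to the line $v+\R\xi$. The points of $B_L$ within distance $\eta\le1$ of this line have mass at most $C\|f\|_{L^2(B_L)}(L\eta)^{1/2}$. This is less than $c_2L^{-2}/2$ if $\eta=cL^{-5}(1+\|f\|_{L^2(B_L)})^{-2}$. Integrating over the remaining points, where $|v-w|\ge\max\{c_1/2,|v|-L\}$, gives (a).

(b) Put $D_w=\int|v-w|^\gamma|(v-w)\wedge\nabla h|^2\dd v$, so that $\int\bar a\nabla h\cdot\nabla h=\int D_wf(w)\dd w$. By \eqref{e:pairs}, some $(w^1,w^2)\in S$ satisfies
\[D:=D_{w^1}+D_{w^2}\le CL^2\int\bar a\nabla h\cdot\nabla h.\]
After a rigid motion, $w^i=(z_i,0,\dots,0)$. On the support of $h$ we have $|v-w^i|\le2R$. Let $\eta=\mu^{\delta_0}$. We estimate $h$ separately inside and outside the slab $\{|v_2|<\eta\}$.

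The vector field $X_i=(v_1-z_i)\partial_2-v_2\partial_1$ is divergence free, and $|X_ih|\le|(v-w^i)\wedge\nabla h|$. Let $\zeta=\max\{-\eta,\min\{v_2,\eta\}\}$ and $\phi_i=|v_1-z_i|^\gamma(v_1-z_i)\zeta$. Then
\[X_i\phi_i=|v_1-z_i|^{2+\gamma}\mathbf 1_{\{|v_2|<\eta\}}-(1+\gamma)|v_1-z_i|^\gamma v_2\zeta,\qquad\int h^2X_i\phi_i=-2\int\phi_ihX_ih.\]
Also $|\phi_i|\le\eta(2R)^{1+\gamma/2}|v-w^i|^{\gamma/2}$ on the support of $h$. Summing over $i$ and using $\max_i|v_1-z_i|\ge c_1/2$, we get
\begin{equation}\label{e:inside}
\int_{|v_2|<\eta}h^2\le C\eta R^{1+\gamma}\big(D+\|h\|_2^2\big).
\end{equation}

Now let $|v_2|\ge\eta/2$ and $p_i=v-w^i$. Then $|p_i|\ge\eta/2$ and $|p_1\wedge p_2|\ge c_1\eta/2$. The triangle inequality for sines of angles between lines gives
\[|p_1\wedge p_2||\xi|\le|p_1||p_2\wedge\xi|+|p_2||p_1\wedge\xi|.\]
Hence $\int_{|v_2|\ge\eta/2}|\nabla h|^2\le CR^2\eta^{-2-\gamma}D$. We apply the Faber--Krahn inequality
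\begin{equation}\label{e:FK}
\|g\|_2^2\le C|\{g\ne0\}|^{2/d}\|\nabla g\|_2^2
\end{equation}
to $g=\chi(v_2/\eta)h$, where $\chi=0$ on $[-\frac12,\frac12]$ and $\chi=1$ outside $(-1,1)$. This yields
\[\int_{|v_2|\ge\eta}h^2\le C\mu^{2/d}\eta^{-2-\gamma}R^2\big(D+\|h\|_2^2\big).\]
Since $\mu^{2/d}\eta^{-2-\gamma}=\eta$, adding \eqref{e:inside} proves (b).
\end{proof}

Next we state a local estimate for linear equations that need not be uniformly elliptic. Its proof is in Appendix \ref{s:A}.

\begin{proposition}\label{p:local}
Let $g\ge0$, with $g,\nabla_vg,(\partial_t+v\cdot\nabla_x)g\in L^2(Q_1)$, solve
\[\partial_tg+v\cdot\nabla_xg=\nabla_v\cdot(A\nabla_vg+Bg)\quad\text{in }Q_1,\]
where $A$ is symmetric, $0\le A\le\Lambda I$, and $|B|+|\nabla_v\cdot B|\le\Lambda$. Let $2\le p<\infty$ and $q=8d+4$.
\begin{enumerate}
\item[(a)] Let $\delta>0$. Suppose that for a.e.\ $(t,x)$, all $k\ge1$, and all $h\in H^1_0(B_1)$ vanishing a.e.\ on $\{g(t,x,\cdot)\le k\}$,
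\[\int h^2\dd v\le k^{-\delta}\int(A\nabla h\cdot\nabla h+h^2)\dd v.\]
Then $\|g\|_{L^p(Q_{1/2})}\le C(d,\Lambda,\delta,p)$.
\item[(b)] Suppose $A\ge\lambda(t,x)I$ in $Q_{1/2}$, and $\|1/\lambda\|_{L^q(Q_{1/2})}\le K$ with $K\ge1$. Then
\[\|g\|_{L^\infty(Q_{1/4})}\le C(d,\Lambda,p)K^{q/p}\|g\|_{L^p(Q_{1/2})}.\]
\end{enumerate}
\end{proposition}

We apply this to the rescaled functions
\begin{equation}\label{e:scale}
g(t,x,v)=k_0^{-1}f\big(t_0+R^{-\gamma}t,\ x_0+R^{-\gamma}tv_0+R^{1-\gamma}x,\ v_0+Rv\big),
\end{equation}
for which $A=R^{-2-\gamma}\bar a$ and $B=R^{-1-\gamma}\bar b$. If $R\ge L$, $R^{-\gamma}\le t_0/2$, and $|v_0|\le2R$, then $\Lambda$ is universal by Lemma \ref{l:abc}.

\begin{theorem}\label{t:poly}
There are universal $C$ and $N_0$ such that
\[f(t,x,v)\le C\big(G^{1/\gamma}+t^{-1/\gamma}+|v|\big)^{N_0}.\]
Moreover, $f$ is uniformly continuous on $[t_1,T]\times\R^d\times B_R$ for all $t_1,R>0$.
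\end{theorem}

\begin{proof}
In \eqref{e:scale}, take $v_0=0$ and any $R\ge2L+(2/t_0)^{1/\gamma}$. For each $(t,x)$, the set $\{f>kk_0\}$ has measure at most $M_0/(kk_0)$. For $k_0\ge M_0$ and $h$ as in Proposition \ref{p:local}(a), Lemma \ref{l:coercive}(b) gives, after rescaling,
\[\int h^2\le CR^{4+2\gamma}\Big(\frac{M_0}{kk_0}\Big)^{\delta_0}\int(A\nabla h\cdot\nabla h+h^2).\]
Choosing $k_0=CR^{(4+2\gamma)/\delta_0}$ with $C$ large, we obtain $\|g\|_{L^{4q}(Q_{1/2})}\le C$.

By Lemma \ref{l:coercive}(a), $A\ge\lambda I$ with
\[\lambda(t,x)=cR^{-n}\big(1+\|g(t,x,\cdot)\|_{L^2(B_{1/2})}\big)^{-4}\]
for a universal $n$. Thus $\|1/\lambda\|_{L^q(Q_{1/2})}\le CR^n$. Proposition \ref{p:local}(b) now bounds $k_0g$ in $Q_{1/4}$ by a universal power of $R$, which proves the estimate.

On $[t_1/2,T]\times\R^d\times B_{2R}$, we now know that $f,\bar a,\bar b,\bar c$ are bounded. By Lemma \ref{l:coercive}(a), $\bar a$ is uniformly elliptic there. The main theorem of \cite{GIMV} states that weak solutions of
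\[\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot(A\nabla_vf)+B\cdot\nabla_vf+s,\]
with $A$ uniformly elliptic and $A,B,s$ bounded, satisfy interior H\"older estimates up to the final time. The constants depend only on these bounds, the cylinders, and the local $L^2$ norm of $f$. Taking $s=\bar cf$ gives the continuity.
\end{proof}

Boundedness is not enough for our maximum principle. The drift $\bar b$ brings particles in from infinite velocity in finite time, and a constant flux corresponds to the profile $|v|^{-d-\gamma}$. The next lemma excludes such a flux.

\begin{lemma}\label{l:decay}
For each $t_1>0$, we have $f\le C\vv^{-d-\gamma-1/2}$ for $t\ge t_1$, with $C$ depending also on $G$ and $t_1$.
\end{lemma}

\begin{proof}
All constants in this proof may depend on $G$ and $t_1$. By Theorem \ref{t:poly}, only large $|v|$ needs attention. For $t\ge t_1/2$ and $|v|$ large, Lemma \ref{l:coercive}(a) gives $\bar a\ge c|v|^\gamma I$. Integrating over $w\in B_L$ also gives $\bar a\xi\cdot\xi\ge c|v|^\gamma(\frac12|v\wedge\xi|^2-L^2|\xi|^2)$. Together these imply
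\begin{equation}\label{e:aniso}
\bar a\,\xi\cdot\xi\ge c|v|^\gamma\big(|v\wedge\xi|^2+|\xi|^2\big).
\end{equation}

In \eqref{e:scale}, take $t_0\ge t_1$, $|v_0|=2R$ large, and $k_0=C_1R^{-d-\gamma-1}$. By \eqref{e:G}, the set $\{v\in B_1:g>k\}$ has measure at most $G/(C_1kR)$.

On $B_1$, use polar coordinates $(r,y)$ centered at $-v_0/R$. Here $r\in(1,3)$, and $y\in\R^{d-1}$ is a chart for the relevant spherical cap. These coordinates are uniformly bi-Lipschitz. By \eqref{e:aniso},
\[\int A\nabla h\cdot\nabla h\dd v\ge c\int\big(|\nabla_yh|^2+R^{-2}|\partial_rh|^2\big)\dd r\dd y.\]
Stretch $r$ by the factor $R$ and apply \eqref{e:FK}. If $h$ vanishes on $\{g\le k\}$, the right side is at least $c(C_1k)^{2/d}\int h^2$. For $C_1$ large, Proposition \ref{p:local}(a) gives $\|g\|_{L^{4q}(Q_{1/2})}\le C$. Part (b), with $\lambda=cR^{-2}$ and $p=4q$, then gives $g(0)\le CR^{1/2}$, which is the claim.
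\end{proof}

\section{Gaussian decay}

We begin with the maximum principle. If $\psi=e^{-\Phi(r)}$ with $r=|v|$, then
\begin{equation}\label{e:radial}
\frac{\tr(\bar aD_v^2\psi)}\psi=\bar a\,\hat v\cdot\hat v\,\Big(\Phi'^2-\Phi''+\frac{\Phi'}r\Big)-\frac{\Phi'}r\tr\bar a.
\end{equation}

\begin{lemma}\label{l:max}
Let $0<t_1<t_2\le T$, and let $\psi\ge0$ be $C^1$ in $(t,x)$ and $C^2$ in $v$ on $(t_1,t_2]\times\R^{2d}$.
\begin{enumerate}
\item[(a)] If $\cL\psi\ge0$ a.e.\ in $\{f>\psi\}$, and $(f-\psi)_+\to0$ locally uniformly as $t\downarrow t_1$, then $f\le\psi$.
\item[(b)] If $\cL\psi\le0$ a.e.\ in $\{\psi>f\}$, $(\psi-f)_+\to0$ locally uniformly as $t\downarrow t_1$, and $\vv^{d+\gamma+1/2}\psi$ is bounded, then $\psi\le f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi=e^{Kt}\vv^{-d-\gamma-1/2}(1+|x|^2+|v|^2)^{1/8}$. Then $|v\cdot\nabla_x\Psi|\le\Psi$. For fixed $(t,x)$, write $\Psi=e^{-\Phi(r)}$. Uniformly in $(t,x)$, the quantities $r\Phi'$ and $r^2\Phi''$ are bounded, and $r\Phi'\ge d+\gamma+\frac18$ for large $r$. By \eqref{e:radial} and Lemma \ref{l:abc},
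\[\frac{\tr(\bar aD_v^2\Psi)+\bar c\Psi}\Psi\le-\tfrac18(d-1)M_fr^\gamma+o(r^\gamma)\quad\text{as }r\to\infty.\]
The left side is also bounded for bounded $r$. Hence $\cL\Psi\ge0$ for $K$ large, depending on $G$.

Let $w=f-\psi$ in case (a) and $w=\psi-f$ in case (b), and put $z=(w-\eps\Psi)_+$. By Lemma \ref{l:decay} in case (a), and by hypothesis in case (b), $z$ is supported in a fixed compact set of $(x,v)$. It vanishes for $t$ near $t_1$. Also $\cL(w-\eps\Psi)\le0$ on $\{z>0\}$. Testing against $z$ gives
\[\frac{\dd}{\dd t}\iint z^2\le\iint\bar cz^2,\]
so $z=0$ by Gr\"onwall's inequality. Now let $\eps\to0$.
\end{proof}

Until the end of the proof of Theorem \ref{t:main}, we fix $\bar\alpha\in(0,\alpha_*)$ and allow constants to depend on it. The point of the next lemma is that $G$ restricts only the range of velocities, and not the exponent.

\begin{lemma}\label{l:super}
If $0<\alpha\le\bar\alpha$ and $|v|\ge C_1\big(\alpha^{-1/2}+(\alpha G)^{1/\gamma}\big)$, with $C_1$ large, then
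\[\cL e^{-\alpha|v|^2}\ge c\alpha|v|^{2+\gamma}e^{-\alpha|v|^2}.\]
\end{lemma}

\begin{proof}
Let $r=|v|$. The number $G^{1/(2+\gamma)}$ is a weighted geometric mean of $\alpha^{-1/2}$ and $(\alpha G)^{1/\gamma}$, so it is at most $r$. Lemma \ref{l:abc} gives
\begin{align*}
e^{\alpha r^2}\cL e^{-\alpha r^2}&=2\alpha\tr\bar a-4\alpha^2r^2\,\bar a\,\hat v\cdot\hat v-\bar c\\
&\ge2\alpha M_fr^{2+\gamma}\Big[(d-1)\Big(1-\frac{\sqrt{e_0}}r\Big)^{2+\gamma}-2(1+\eps)\bar\alpha e_0\Big]-C_\eps\alpha^2Gr^2-Cr^\gamma.
\end{align*}
Since $2\bar\alpha e_0<d-1$, the bracket is bounded below by a positive constant once $\eps$ is small and $C_1$ is large. The last two terms are at most $(C_\eps C_1^{-\gamma}+CC_1^{-2})\alpha r^{2+\gamma}$ in absolute value, so they are absorbed for $C_1$ large.
\end{proof}

\begin{theorem}\label{t:gaussG}
For $C_2$ large and all $0<\alpha\le\bar\alpha$, we have $f(t,x,v)\le\exp\big(\alpha(2R(t)^2-|v|^2)\big)$, where
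\[R(t)=C_2\Big[\big(\alpha^{-1}\log(2+\alpha^{-1})\big)^{1/2}+(\alpha G)^{1/\gamma}+t^{-1/\gamma}\Big].\]
\end{theorem}

\begin{proof}
Fix $s>0$. For $t>s$, let $R=R(t-s)$ and $\psi=\exp(\alpha(2R^2-|v|^2))$. Then $\psi\to\infty$ locally uniformly as $t\downarrow s$.

Suppose $|v|\le R$. Theorem \ref{t:poly} gives $f\le C\big((2+\alpha^{-1/\gamma})R\big)^{N_0}$, so that
\[\log f\le C\log(2+\alpha^{-1})+\tfrac12N_0\log(\alpha R^2).\]
Since $\alpha R^2\ge C_2^2\log(2+\alpha^{-1})$, we get $f\le e^{\alpha R^2}\le\psi$ for $C_2$ large.

Suppose $|v|\ge R$. We have $|\dot R|\le\gamma^{-1}C_2^{-\gamma}R^{1+\gamma}$, so Lemma \ref{l:super} gives
\[\cL\psi\ge\big(4\alpha R\dot R+c\alpha R^{2+\gamma}\big)\psi\ge0\]
for $C_2$ large. Apply Lemma \ref{l:max}(a) and let $s\to0$.
\end{proof}

We can now remove the dependence on $G$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal G(s)=2+\operatorname{ess\,sup}_{t>s,\,x}G_f(t,x)$, and suppose $2s<T$. Apply Theorem \ref{t:gaussG} to $f(s+\cdot)$, with $G=\mathcal G(s)$ and $\alpha=\bar\alpha G^{-2/(2+\gamma)}$. For $t\ge2s$ and $|v|\ge2R$, we get $f\le e^{-\alpha|v|^2/2}$, where
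\[R=R(s)\le C\big(G^{1/(2+\gamma)}(\log G)^{1/2}+s^{-1/\gamma}\big).\]
Using the energy bound in $B_{2R}$ and this decay outside $B_{2R}$,
\[G_f(t,x)\le e_0M_0(2R)^\gamma+C\alpha^{-(d+2+\gamma)/2}e^{-\alpha R^2}.\]
The last term is bounded if $C_2$ is large. Since $\gamma/(2+\gamma)<1$, it follows that
\[\mathcal G(2s)\le\tfrac14\mathcal G(s)+C(1+s^{-1}).\]
The quantity $Z=\sup_{0<s<T}\min\{s,1\}\mathcal G(s)$ is finite by \eqref{e:G}, and the last inequality gives $Z\le Z/2+C$. Hence $G_f\le C(1+t^{-1})$.

Now apply Theorem \ref{t:gaussG} starting from time $t/2$, with $\alpha=\bar\alpha$ and $G=C(1+t^{-1})$. The resulting radius satisfies $R\le C(1+t^{-1/\gamma})$, which proves \eqref{e:gauss}. Finally, $f\le1$ for $|v|\ge2R$, and Theorem \ref{t:poly} gives $f\le C(1+t^{-N_0/\gamma})$ for $|v|\le2R$. Taking $\bar\alpha=\alpha_*/2$ makes the constants in the last two estimates of the theorem universal.
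\end{proof}

By \eqref{e:gauss} and Theorem \ref{t:poly}, all velocity moments of $f$ are bounded and uniformly continuous on $[t_1,T]\times\R^d$ for $t_1>0$. In particular, \eqref{e:hydro} holds at every point.

We also need a rough lower bound. For $\gamma\le1$ it follows from \cite[Theorem 1.3(b)]{S}, whose barrier we reuse in the second step.

\begin{lemma}\label{l:lower}
For each $t_*>0$ there is $C_*$ such that $f\ge\exp(-C_*\vv^2)$ for $t\ge t_*$.
\end{lemma}

\begin{proof}
Constants may depend on $t_*$. Let $t_1=t_*/2$. We first show that $f(t,x,v)\ge c$ for $t\ge t_1$ and $|v|\le1$.

Let $0<\tau\le t_1/2$. By \eqref{e:hydro} and uniform continuity, there are $c_1,\eta,R_1>0$, independent of $t,x,\tau$, and a point $v_1\in B_{R_1}$, such that $f(t-\tau,\cdot,\cdot)\ge c_1$ on $B_\eta(x)\times B_\eta(v_1)$. Put $R_2=R_1+1+\eta$, and fix $\tau$ with $R_2\tau\le\eta/4$. Let $V(s)$ be affine, with $V(t-\tau)=v_1$ and $V(t)=v$. Define
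\[\psi(s,y,w)=c_1e^{-K(s-t+\tau)}\chi\big(|y-x|+R_2(s-t+\tau)\big)\zeta_+^3,\qquad\zeta=1-\eta^{-2}|w-V(s)|^2,\]
where $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,\eta/2]$ and to $0$ on $[\eta,\infty)$.

The transport derivative of the factor $\chi$ is nonpositive, because $|w|\le R_2$ on the support of $\psi$. By local ellipticity,
\[\partial_s\zeta^3-\tr(\bar aD^2_w\zeta^3)\le C\zeta^2-c\zeta(1-\zeta)\le K\zeta^3\qquad\text{where }\zeta>0,\]
if $K$ is large. Lemma \ref{l:max}(b) gives $f(t,x,v)\ge c_1e^{-K\tau}=:c_2$.

Next, let $\psi=c_2e^{-\beta(t)|v|^2}$ with $\beta=\beta_0(1+(t-t_1)^{-1})$. Then $\psi\le f$ for $|v|\le1$. For $|v|\ge1$, Lemmas \ref{l:abc} and \ref{l:coercive}(a) give
\[\cL\psi/\psi\le\beta_0^{-1}\beta^2|v|^2-c\beta^2|v|^{2+\gamma}+C\beta|v|^{2+\gamma}\le0\]
for $\beta_0$ large. Lemma \ref{l:max}(b) finishes the proof.
\end{proof}

\section{The exact rate of decay}

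Fix $t_0\in(0,T]$. In this section, constants may depend on $t_0$ and $f$. We write $\nu(x)$, $\theta_\perp(x,\omega)$, $\theta^*(x)$, $\Theta(x)$ for the values at time $t_0$.

The functions $\nu$ and $\theta_\perp$ are bounded, uniformly continuous, and bounded below by a positive constant. For $\theta_\perp$, the lower bound holds because \eqref{e:gauss} limits the mass within distance $\eta$ of any line to $C\eta^{d-1}$. For $\eps>0$, let $U=U_\eps$ be a mollification of $u_f(t_0,\cdot)$ with $|U-u_f(t_0,\cdot)|\le\eps$ and $|\nabla U|\le C_\eps$.

\begin{lemma}\label{l:asym}
For each small $\eps$ there is $\eta>0$ with the following property. Suppose $t_0-\eta\le t\le t_0$, $|x-x'|\le\eta$, and $p=v-U(x')$ satisfies $|p|\ge1/\eta$. Then for all $P\in\R$ and $\xi\perp p$,
\[\bar a(t,x,v)(P\hat p+\xi)\cdot(P\hat p+\xi)=(1+O(\eps))\,\nu(x')|p|^\gamma\Big(\theta_\perp(x',\hat p)P^2+\frac{|p|^2|\xi|^2}{d-1}\Big).\]
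In particular, $\tr\bar a=(1+O(\eps))\nu(x')|p|^{2+\gamma}$ and $\bar a\,\hat p\cdot\hat p=O(|p|^\gamma)$.
\end{lemma}

\begin{proof}
Put $\zeta=|p|\xi$, and normalize so that $P^2+|\zeta|^2=1$. The left side, divided by $|p|^\gamma$, equals
\[\int\Big|\hat p-\frac y{|p|}\Big|^\gamma\Big|\hat p\wedge(\zeta+Py)-\frac{y\wedge\zeta}{|p|}\Big|^2f(t,x,U(x')+y)\dd y.\]
By \eqref{e:gauss}, up to an error tending to zero uniformly as $|p|\to\infty$, this is
\[M_f\big|\hat p\wedge\big(\zeta+P(u_f-U(x'))\big)\big|^2+(d-1)M_f\,\theta_\perp(t,x,\hat p)P^2,\]
with $M_f$ and $u_f$ evaluated at $(t,x)$. For small $\eta$ we have $|u_f(t,x)-U(x')|\le2\eps$. The conclusion follows from uniform continuity and the lower bounds on $\nu$ and $\theta_\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tail}, upper bound]
Given $\delta>0$, we first construct a smooth $\vartheta(x)\geq c$, with bounded gradient and $|\vartheta-\Theta|\le3\delta$, such that for all large $r$ and all $x,\omega$,
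\begin{equation}\label{e:HJ}
\tfrac12r^{1-\gamma}\omega\cdot\nabla\vartheta+\nu\,\big(\vartheta-\theta_\perp(\cdot,\omega)\big)\ge c\delta.
\end{equation}
If $\gamma<1$, take the constant $\Theta+\delta$. If $\gamma>1$, take $2\delta$ plus a fine mollification of $\theta^*$.

If $\gamma=1$, note that $\Theta$ lies between $\inf\theta_\perp$ and $\sup\theta_\perp$. In \eqref{e:control}, use curves that begin with the segment from $x$ to $x-h\omega$. Since $\theta_\perp$ is even in $\omega$, this gives
\[\Theta(x)\ge2h\nu(x)\theta_\perp(x,\omega)+(1-2h\nu(x))\Theta(x-h\omega)-o(h),\]
uniformly in $x$ and $\omega$. So $\Theta$ is Lipschitz, and $\frac12\omega\cdot\nabla\Theta+\nu(\Theta-\theta_\perp(\cdot,\omega))\ge0$ a.e. By uniform continuity, $2\delta$ plus a fine mollification of $\Theta$ satisfies \eqref{e:HJ}.

Let $p=v-U(x)$ and $\Phi=|p|^2/(2\vartheta(x))$. By Lemma \ref{l:asym} with $x'=x$, for $t\in[t_0-\eta,t_0]$ and $|p|\to\infty$,
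\[e^\Phi\cL e^{-\Phi}=\frac{|p|^{2+\gamma}}{\vartheta^2}\Big[\tfrac12|p|^{1-\gamma}\hat p\cdot\nabla\vartheta+\nu\big(\vartheta-\theta_\perp(x,\hat p)\big)+O(\eps)+o(1)\Big].\]
Here $\bar c$ and the terms containing $\nabla U$ or $U\cdot\nabla\vartheta$ have been absorbed in $o(1)$. Fix $\eps$ much smaller than $\delta$. Then the right side is at least $c\delta|p|^{2+\gamma}$ for large $|p|$.

Let $t_1=t_0-\eta$, $R(t)=C_3(1+(t-t_1)^{-1/\gamma})$, and $K=\sup_{t\ge t_1}f$. Define
\[\psi=K\exp\big(R(t)^2/\inf\vartheta-\Phi\big).\]
Then $\psi\ge f$ for $|p|\le R(t)$. Since $|\dot R|\le\gamma^{-1}C_3^{-\gamma}R^{1+\gamma}$, we have $\cL\psi\ge0$ for $|p|\ge R(t)$ if $C_3$ is large. Lemma \ref{l:max}(a) gives $f\le\psi$. Hence
\[\limsup_{|v|\to\infty}|v|^{-2}\log f(t_0,x,v)\le-\frac1{2\vartheta(x)},\]
and we let $\delta\to0$.
\end{proof}

For the lower bound, we transport positivity along the path of a fast particle, which we trace backward from $(t_0,x_0)$. Its route is a curve $Y$, its speed is $R\varphi(\sigma)$, and the parameter $\sigma$ is elapsed time weighted by the collision rate.

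\begin{lemma}\label{l:path}
Fix $\sigma_1,K>0$ and a positive $\varphi\in C^1([0,\sigma_1])$ with $\varphi(0)=1$. Given $R>0$ and a unit-speed $C^2$ curve $Y$ with $Y(0)=x_0$ and $|Y''|\le K\max\{1,R^{\gamma-1}\}$, define $s(\sigma)$ and $I$ by
\[s'=\frac{(R\varphi)^{1-\gamma}}{\nu(Y(s))},\quad s(0)=0,\qquad I=\int_0^{\sigma_1}\frac{(\varphi-\varphi')^2}{4\theta_\perp(Y(s),Y'(s))}\dd\sigma.\]
If $\eps$ is small and $R$ is large, depending on $\eps,K,\sigma_1,\varphi$ but not on $Y$, then
\[-\log f\big(t_0,x_0,U_\eps(x_0)-RY'(0)\big)\le R^2\big(I+C_4\varphi(\sigma_1)^2+C_5\eps\big).\]
Here $C_4$ is independent of $\sigma_1,\varphi,K,\eps$, and $C_5$ is independent of $K,\eps$.
\end{lemma}

\begin{proof}
Constants $c,C$ may depend on $\varphi$ and $\sigma_1$. The symbol $o(\cdot)$ refers to $R\to\infty$ with $\eps$ and $K$ fixed.

\emph{The path.} Put $r=R\varphi(\sigma)$, $X=Y(s(\sigma))$, and $\omega=-Y'(s(\sigma))$. Abbreviate $\nu=\nu(X)$ and $\theta=\theta_\perp(X,\omega)$. Introduce time by $\dd t/\dd\sigma=-1/(\nu r^\gamma)$, with $t=t_0$ at $\sigma=0$. Then $\sigma_1$ corresponds to a time $t_1\ge t_0-CR^{-\gamma}$. With dots denoting $t$-derivatives,
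\[\dot X=r\omega,\qquad|\dot\omega|\le CK(R+R^\gamma),\qquad\dot r+\nu r^{1+\gamma}=\nu r^\gamma R(\varphi-\varphi').\]
In particular,
\begin{equation}\label{e:action}
\int_{t_1}^{t_0}\mathcal A\dd t=R^2I,\qquad\text{where}\quad\mathcal A=\frac{(\dot r+\nu r^{1+\gamma})^2}{4\nu\theta r^\gamma}.
\end{equation}

\emph{The barrier.} Let $\ell=\log R$ and $p=v-U(X(t))$. Put
\[q_1=\frac{(|p|-r)^2}{\ell^2},\qquad q_2=\frac{R^2|\hat p-\omega|^2}{\ell^2},\qquad H(q)=-\frac1\eps\log(1-q).\]
In the tube $\{q_1<1,\ q_2<1\}$, let
\[\Phi_i=H(q_i),\qquad\Phi=\beta(t)+\Phi_1+\Phi_2,\qquad\psi=\chi(t,x)e^{-\Phi}.\]
Outside the tube, let $\psi=0$. For $\eps\le1/3$, this function is $C^2$ in $v$.

In the tube, $|v-\dot X|\le C'\ell$. We take $\chi=\chi_0(|x-X(t)|+C'\ell(t-t_1))$, where $\chi_0$ is smooth and nonincreasing, equal to $1$ on $[0,\rho]$ and to $0$ on $[2\rho,\infty)$, and $\rho=2C'\ell(t_0-t_1)$. Then $(\partial_t+v\cdot\nabla_x)\chi\le0$ in the tube. Since $\rho\to0$, Lemma \ref{l:asym} applies on the support of $\psi$ with $x'=X(t)$. As $\bar c\ge0$, we will have $\cL\psi\le0$ provided that
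\begin{equation}\label{e:goal}
\partial_t\Phi+\bar a\nabla_v\Phi\cdot\nabla_v\Phi-\tr(\bar aD_v^2\Phi)\ge0.
\end{equation}

\emph{Derivatives.} Write $\nabla_v\Phi_1=P\hat p$ and $\nabla_v\Phi_2=\xi$, so that $\xi\perp p$. In the tube, $|p|=(1+o(1))r$ and $\hat p=\omega+o(1)$. Also $|\nabla_vq_i|$ is comparable to $\sqrt{q_i}/\ell$, and $|D_v^2q_2|\le C\ell^{-2}$. The function $H$ satisfies $H''=\eps H'^2$ and $H'\le\eps^{-1}+\eps qH'^2$. Therefore
\[D_v^2\Phi_1=P_1\,\hat p\otimes\hat p+\frac P{|p|}(I-\hat p\otimes\hat p),\qquad|P_1|\le\frac C{\eps\ell^2}+C\eps P^2,\qquad|D_v^2\Phi_2|\le\frac C{\eps\ell^2}+C\eps|\xi|^2.\]
Lemma \ref{l:asym} then gives
\begin{align*}
\tr(\bar aD_v^2\Phi)&\le\nu r^{1+\gamma}P+C\eps\big(R^{1+\gamma}|P|+R^\gamma P^2+R^{2+\gamma}|\xi|^2\big)+o(R^{2+\gamma}),\\
\bar a\nabla_v\Phi\cdot\nabla_v\Phi&\ge(1-C\eps)\nu\theta r^\gamma P^2+cR^{2+\gamma}|\xi|^2.
\end{align*}
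The time derivative is
\[\partial_t\Phi=\dot\beta-\dot rP-\frac{\dd U(X)}{\dd t}\cdot\nabla_v\Phi-2H'(q_2)\frac{R^2}{\ell^2}(\hat p-\omega)\cdot\dot\omega.\]
Here $|\dd U(X)/\dd t|\le C_\eps R$, and the last term is at most $CR|\dot\omega||\xi|$ in absolute value.

\emph{Conclusion.} For small $\eps$ and large $R$, the left side of \eqref{e:goal} is therefore at least
\begin{multline*}
\dot\beta+\Big[(1-C\eps)\nu\theta r^\gamma P^2-(\dot r+\nu r^{1+\gamma})P-C\eps R^{1+\gamma}|P|\Big]\\
+\Big[cR^{2+\gamma}|\xi|^2-C_{\eps,K}(R^2+R^{1+\gamma})|\xi|\Big]-o(R^{2+\gamma}).
\end{multline*}
Minimizing over $P$, the first bracket is at least $-\mathcal A-C\eps R^{2+\gamma}$. Minimizing over $|\xi|$, the second is at least $-C_{\eps,K}(R^{2-\gamma}+R^\gamma)=-o(R^{2+\gamma})$. So \eqref{e:goal} holds if $\dot\beta=\mathcal A+C\eps R^{2+\gamma}$ with $C$ large.

At time $t_1$, we have $\vv\le2R\varphi(\sigma_1)$ in the tube. By Lemma \ref{l:lower} with $t_*=t_0/2$, the choice $\beta(t_1)=4C_*R^2\varphi(\sigma_1)^2$ makes $\psi\le f$ at that time. Lemma \ref{l:max}(b) now gives $f\ge e^{-\beta(t_0)}$ at the center of the tube at time $t_0$. The result follows from \eqref{e:action}.
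\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tail}, lower bound]
Fix $x_0$ and $\delta_1>0$. It suffices to find $\sigma_1,\varphi,K$ such that, for all large $R$ and every prescribed direction $Y'(0)$, some curve admissible in Lemma \ref{l:path} has
\begin{equation}\label{e:want}
I+C_4\varphi(\sigma_1)^2\le\frac1{2\Theta(x_0)}+\delta_1.
\end{equation}
Indeed, every $v$ can be written as $U_\eps(x_0)-RY'(0)$, with $R/|v|\to1$ as $|v|\to\infty$. We then let $|v|\to\infty$, $\eps\to0$, and $\delta_1\to0$, in that order.

If $\gamma\ne1$, take $\varphi=e^{-\sigma}$, so that $I=\int_0^{\sigma_1}e^{-2\sigma}\theta_\perp^{-1}\dd\sigma$. Fix $\sigma_1$ with $C_4e^{-2\sigma_1}\le\delta_1/2$. Note that $s'$ is comparable to $R^{1-\gamma}$ on $[0,\sigma_1]$. To obtain \eqref{e:want}, it is enough to arrange, for arbitrarily small $\delta$, that $\theta_\perp(Y,Y')\ge\Theta(x_0)-\delta$ outside a set of $\sigma$ of measure $C\delta+o(1)$.

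\emph{Case $\gamma>1$.} Choose $\omega_*$ with $\theta_\perp(x_0,\omega_*)=\theta^*(x_0)$. Let $Y$ turn to the direction $\omega_*$ within length $\delta R^{1-\gamma}$, and then go straight. This is admissible with $K=C/\delta$. The turn occupies a $\sigma$-interval of length at most $C\delta$. Since $s(\sigma_1)\to0$, the required property follows by continuity.

\emph{Case $\gamma<1$.} Choose $\omega_*$ and a ball on which $\theta_\perp(\cdot,\omega_*)>\Theta-\delta$. Inside this ball, take a closed $C^2$ curve made of two segments parallel to $\omega_*$, joined by turns that occupy a fraction at most $\delta$ of its length. Let $Y$ join this loop and then go around it forever. The joining arc can be chosen with length and curvature bounded independently of $Y'(0)$ and $R$. Since $R^{1-\gamma}\to\infty$, the joining arc and the turns occupy a set of $\sigma$ of measure at most $C\delta+o(1)$.

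\emph{Case $\gamma=1$.} Now $\sigma=\int_0^s\nu(Y)$, independently of $R$ and $\varphi$. The functional in \eqref{e:control} equals
\[J(Y)=\int_0^\infty2\theta_\perp(Y,Y')e^{-2\sigma}\dd\sigma.\]
It is continuous under $L^1_{loc}$ convergence of $Y'$. So there is a smooth, eventually straight curve $Y_0$ such that $J=J(Y_0)$ is as close to $\Theta(x_0)$ as we wish. Let $\theta(\sigma)$ be the value of $\theta_\perp$ along $Y_0$, and set
\[\varphi(\sigma)=\frac{e^\sigma}J\int_\sigma^\infty2\theta(\sigma')e^{-2\sigma'}\dd\sigma'.\]
Then $\varphi(0)=1$, $\varphi\le Ce^{-\sigma}$, and $\varphi-\varphi'=2\theta e^{-\sigma}/J$. Hence, along $Y_0$,
\[I\le J^{-2}\int_0^\infty\theta e^{-2\sigma}\dd\sigma=\frac1{2J}.\]
Fix $\sigma_1$ large. Finally, modify $Y_0'$ on $[0,\delta]$ so that it starts from the prescribed direction, keeping the curvature at most $C/\delta$. As $\delta\to0$, the resulting change in $I$ tends to zero uniformly in that direction. This proves \eqref{e:want}.
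\end{proof}

It remains to construct the examples.

\begin{proof}[Proof of Proposition \ref{p:sharp}]
We use spatially homogeneous solutions whose initial data are finite sums of Gaussians. By \cite[Theorems 3 and 6]{DV00} (see also \cite[Theorem 2]{FH}), such data have a solution with the following properties. It conserves mass, momentum, and energy, it is weakly continuous at $t=0$, and all its moments are bounded in time. For each $s>0$, it is bounded in every weighted Sobolev space on $[s,\infty)$. For these solutions, $\Theta=\theta^*$ in all cases of Theorem \ref{t:tail}.

(a) Start from the centered Gaussian of mass one with covariance $\operatorname{diag}(\frac{e_0-\eta}2,\frac{e_0-\eta}2,\eta)$. Here $\alpha_*=1/e_0$, so $\theta^*(0)=(e_0-\eta)/2>1/(2\alpha)$ for small $\eta$. The second moments are continuous in time, so $\theta^*(t)>1/(2\alpha)$ for small $t$. Now apply Theorem \ref{t:tail}.

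(b) Let $\mathcal M$ be the standard Gaussian and $\omega$ a unit vector. Let $f^R$ be the solution starting from
\[(1-R^{-2})\mathcal M+\tfrac12R^{-2}\big(\mathcal M(\cdot-R\omega)+\mathcal M(\cdot+R\omega)\big).\]
This has mass $1$, momentum $0$, and energy $4$. Choose a smooth convex radial function $\phi\ge0$ that vanishes on $B_{R/2}$, with $|\nabla\phi|\le1$ and $\phi\ge|v|-3R/4$. By Jensen's inequality, $\int f^R(0)\phi\ge1/(4R)$. Since $\gamma\le1$, the energy bound gives $|\bar b|\le C\vv^{1+\gamma}$, and so
\[\frac{\dd}{\dd t}\int f^R\phi=\int f^R\big(\tr(\bar aD^2\phi)-2\bar b\cdot\nabla\phi\big)\ge-C\int_{|v|>R/2}|v|^{1+\gamma}f^R\ge-CR^{\gamma-1}.\]
At time $t=c_0R^{-\gamma}$, with $c_0$ small, we therefore have $\int_{|v|>R/2}|v|f^R\ge1/(8R)$. It follows that $G_{f^R}(t)\ge cR^\gamma$, and that $\sup_ve^{\alpha|v|^2}f^R(t)\ge e^{\alpha R^2/10}$ for large $R$.

(c) Maxwellians with large mass, with large temperature, and with small temperature show that $M_0$, $e_0$, and $\theta_0$ are needed. For $m_0$, consider the solutions $\eps f^R(\eps t,v)$ with $\eps=c_0R^{-\gamma}$. They satisfy the other three bounds uniformly in $R$. At $t=1$, their product with $e^{\alpha|v|^2}$ has supremum at least $c_0R^{-\gamma}e^{\alpha R^2/10}$, which tends to infinity.
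\end{proof}

\appendix
\section{Local estimates without uniform ellipticity}\label{s:A}

Here we prove Proposition \ref{p:local}. Constants depend on $d,\Lambda,\delta,p$, and $\nabla$ means $\nabla_v$. Write $\mathcal T=\partial_t+v\cdot\nabla_x$ and $\tilde g=e^{-\Lambda(t+1)}g$. If $F\ge0$ is convex, nondecreasing, and Lipschitz, then $w=F(\tilde g)$ satisfies
\begin{equation}\label{e:sub}
\mathcal Tw\le\nabla\cdot(A\nabla w)+B\cdot\nabla w.
\end{equation}
For $m\ge2$, let $F_{m,n}(s)$ equal $s^{m/2}$ for $s\le n$, continued by its tangent line for $s>n$.

\medskip\noindent\emph{Step 1: Caccioppoli inequality.}
Let $\frac14\le r<r'\le1$. Let $\chi$ be a cutoff equal to $1$ on $Q_r$ and supported in $Q_{r'}$, with first derivatives bounded by $C/(r'-r)$. Test \eqref{e:sub} against $\chi^2w$, and use the identities
\[A\nabla w\cdot\nabla(\chi^2w)=A\nabla(\chi w)\cdot\nabla(\chi w)-w^2A\nabla\chi\cdot\nabla\chi,\qquad\int\chi^2wB\cdot\nabla w=-\frac12\int w^2\nabla\cdot(\chi^2B).\]
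This gives
\begin{equation}\label{e:cacc}
\int A\nabla(\chi w)\cdot\nabla(\chi w)\le\frac C{(r'-r)^2}\int_{Q_{r'}}w^2.
\end{equation}

\medskip\noindent\emph{Step 2: Proof of (a).}
Let $F=F_{p,n}$ and $Z(r)=\int_{Q_r}F(\tilde g)^2$, which is finite for $r\le1$. For $k\ge1$, the function $w=(F(\tilde g)-F(k))_+$ satisfies \eqref{e:sub} and vanishes where $g\le k$. Apply the hypothesis of (a) to $\chi w$ at each $(t,x)$, integrate, and use \eqref{e:cacc}. We obtain
\[Z(r)\le2\int\chi^2w^2+Ck^p\le\frac{C'k^{-\delta}}{(r'-r)^2}Z(r')+Ck^p.\]
Choosing $k^\delta=2C'(r'-r)^{-2}$ gives $Z(r)\le\frac12Z(r')+C(r'-r)^{-2p/\delta}$.

Iterate this along the radii $r_j=1-\frac12\tau^j$, where $\tau<1$ satisfies $\tau^{2p/\delta}>\frac12$. The resulting series converges, so $Z(\frac12)\le C$ independently of $n$. Letting $n\to\infty$ proves (a).

\medskip\noindent\emph{Step 3: Gain of integrability.}
Define $s$ and $p_0$ by $\frac1s=\frac12+\frac1{2q}$ and $\frac1{p_0}=\frac12-\frac1{2q}$. Let $\frac14\le r<r'\le\frac12$ and $r''=(r+r')/2$. By H\"older's inequality and \eqref{e:cacc},
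\[\|\nabla w\|_{L^s(Q_{r''})}\le K^{1/2}\|\lambda^{1/2}\nabla w\|_{L^2(Q_{r''})}\le\frac{CK^{1/2}}{r'-r}\|w\|_{L^2(Q_{r'})}.\]
Now take $\chi$ to be a cutoff between $Q_r$ and $Q_{r''}$, and let $W=\chi w$. By \eqref{e:sub},
\[(\mathcal T-\Delta_v)W\le H_0+\nabla\cdot H_1,\qquad H_0=(\chi B-A\nabla\chi)\cdot\nabla w+w\mathcal T\chi,\quad H_1=\chi A\nabla w-\nabla W.\]

Let $\Gamma(z;z')\ge0$ be the fundamental solution of $\mathcal T-\Delta_v$. Since $W$ is compactly supported and vanishes for $t\le-\frac12$,
\[0\le W(z)\le\int\big(\Gamma(z;z')H_0(z')-\nabla_{v'}\Gamma(z;z')\cdot H_1(z')\big)\dd z'.\]
At time separation $\tau\le1$, the explicit Gaussian form of $\Gamma$ shows that $\Gamma$ and $\nabla_{v'}\Gamma$ have $L^a$ norms at most $C\tau^{-1/2-2d(1-1/a)}$, in either pair of phase variables. So both kernels are in $L^a$ over unit time intervals whenever $1-\frac1a<\frac1{4d+2}$. Since $\frac1s-\frac1{p_0}=\frac1{8d+4}$, Young's inequality gives
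\begin{equation}\label{e:gain}
\|w\|_{L^{p_0}(Q_r)}\le C\big(\|H_0\|_{L^s}+\|H_1\|_{L^s}\big)\le\frac{CK^{1/2}}{(r'-r)^2}\|w\|_{L^2(Q_{r'})}.
\end{equation}

\medskip\noindent\emph{Step 4: Proof of (b).}
Apply \eqref{e:gain} to $w=F_{m,n}(\tilde g)$ and let $n\to\infty$. With $\kappa=p_0/2=q/(q-1)$, we get
\[\|\tilde g\|_{L^{\kappa m}(Q_r)}\le\Big(\frac{CK}{(r'-r)^4}\Big)^{1/m}\|\tilde g\|_{L^m(Q_{r'})}.\]
Iterate with $m_j=p\kappa^j$ and radii $r_j=\frac14(1+2^{-j})$. Since $\sum_{j\ge0}1/m_j=q/p$, the product of the constants is at most $CK^{q/p}$. This proves (b). \qed

\end{document}
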